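\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\def\proof{\noindent{\bf Proof:\quad}}
\def\qed{\hfill$\Box$\medskip}
\def\cM{\mathcal M}
\def\bM{\overline{\mathcal M}}
\def\cH{\mathcal H}
\def\cP{\mathcal P}
\def\cV{\mathcal V}
\def\PP{\mathbb P^1}
\def\DD{\mathbb D}

\title{\bf Equidistribution of the ramified coverings of the sphere in the moduli space of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The simple coverings of the sphere with genus $g$, degree $d$ and prescribed branch points determine finitely many points of the moduli space of curves. It is proved, for every $g$, that these points equidistribute as $d\to\infty$, with error $O(d^{-1/4+\varepsilon})$. The limit is a probability measure that does not depend on the branch points, provided that they are polynomially separated, and it charges no proper subvariety. Consequently the conformal structure of a random covering, together with its area measure, has a scaling limit. The limit is conjectured to be that of Liouville quantum gravity.
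\end{abstract}

\section{Introduction and Background}

Let $\mu_d^{(g)}$ be the number of coverings $f\colon X\to\PP$ of degree $d$, by compact connected Riemann surfaces of genus $g$, with $b=2d+2g-2$ prescribed simple branch points. Coverings are always weighted by $1/|\mathrm{Aut}|$. Goulden and Jackson~\cite{GJ} studied the series $F_g(x,\mathbf p)$ that counts coverings with one further branch point of arbitrary type. They determined $F_2$ and conjectured a general form for $F_g$, which was proved in~\cite{GJV} from the formula of~\cite{ELSV}. It implies that
$$\mu_d^{(g)}/b!\sim b_g\,e^d\,d^{5(g-1)/2-1},\qquad b_g>0.$$
The exponent is that of pure two-dimensional gravity, and Zvonkine~\cite{Zv} proposed random coverings as a model for that theory.

The enumeration says how many Riemann surfaces $X$ arise, but not where they lie in the moduli space. A model of gravity should give a limiting distribution for them, and we prove that it does.

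Fix $g,m\ge0$ with $2g-2+m>0$. A {\em configuration} consists of $b$ branch points and $m$ further points $y_1,\ldots,y_m$ of $\PP$. It is {\em $A$-separated} if its points have mutual spherical distances at least $d^{-A}$. For a function $F$ on $\cM_{g,m}$, let $\langle F\rangle$ be the mean of $F(X,z_1,\ldots,z_m)$ over all coverings with these branch points and all choices of $z_i\in f^{-1}(y_i)$.

\begin{theorem}\label{T1}
There is a probability measure $\nu_{g,m}$ on $\cM_{g,m}$ such that, for every smooth compactly supported $F$ and all $A,\varepsilon>0$,
$$\langle F\rangle=\int F\,d\nu_{g,m}+O(d^{-1/4+\varepsilon})$$
uniformly over $A$-separated configurations. Every proper algebraic subvariety of $\cM_{g,m}$ has $\nu_{g,m}$-measure zero.
\end{theorem}

The branch points need not be random. The $b$-th roots of unity and the integers $1,\ldots,b$ give the same limit as independent uniform points of the sphere. In Section~\ref{Sarea} we deduce that the pull-back of the area measure also has a limit in law. For $g=0$ this concerns rational functions with prescribed critical values.

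The closest earlier work is on the conformal structure of random planar maps, a problem posed in~\cite{DS} and studied conditionally by Curien~\cite{Cu}. Convergence under uniformization has recently been obtained by Holden and Yu~\cite{HY} for tree-weighted maps, and in~\cite{OA} for Fortuin--Kasteleyn maps. Those results identify the limit, but they concern different models and are confined to genus zero. Random simple coverings of genus zero were sampled, and their distances studied, in~\cite{DPS}. We know of no earlier proof, in any genus, that the laws in Theorem~\ref{T1} converge, or even that they are tight.

Our proof does not identify $\nu_{g,m}$, nor show that it has a density. The expected answer is the analogue of the conjectures for maps in~\cite{DKRV,GRV}.

\begin{conjecture}
The measure $\nu_{g,m}$ is the law of the Liouville quantum gravity surface of genus $g$, unit area and parameter $\sqrt{8/3}$, marked at $m$ independent samples from its area measure.
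\end{conjecture}

The method is to insert $F$ into two recurrence equations for the numbers of coverings. Each continues to hold up to an error controlled by $dd^cF$, and the error is bounded by an intersection number that the general form allows us to estimate. Together the two equations give a renewal equation for $\langle F\rangle$ as a function of $d$.

Families with one moving branch point were used by Harris and Morrison~\cite{HM}. Our first equation comes from a divisor relation of the kind used by Ionel~\cite{Io}. The second explores the neighbourhood of one sheet, and its combination with the first was suggested by the use of Euler's formula in the work of Budzinski and Louf~\cite{BL}.

\section{Enumerative and geometric estimates}

The map $\cM_{g,1}\to\cM_g$ is proper and surjective, and $\cM_{0,3}$ is a point. We therefore assume that $m\ge1$ and $(g,m)\ne(0,3)$. Put
$$\chi=2g-2,\qquad \theta=\tfrac52(g-1)+m>0,\qquad \gamma_k=k^k/k!.$$
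The constant $C$ may change at each occurrence.

To {\em normalize} a number of coverings of degree $n$ is to divide it by $e^n$ and by the factorial of the number of simple branch points. Let $H^{(h)}_{k_1,\ldots,k_t}(n)$ be the normalized number of coverings of genus $h$ in which one additional fibre has labelled points of indices $k_1,\ldots,k_t$ and is otherwise unramified. This is $e^{-n}[x^n]\,\partial^tF_h/\partial p_{k_1}\cdots\partial p_{k_t}$ at $\mathbf p=(1,0,0,\ldots)$. We write $H_k=H_k^{(g)}$ and $B_k=H_k^{(0)}$.

\begin{lemma}\label{Lcount}
For fixed $h\ge0$ and $t\ge1$,
\begin{align*}
H^{(h)}_{k_1,\ldots,k_t}(n)&\le C^{k_1+\cdots+k_t}\,n^{5(h-1)/2+t-1},\\
H^{(h)}_k(n)&=b_h\gamma_k\,n^{5(h-1)/2}\bigl(1+O(C^kn^{-1/2})\bigr).
\end{align*}
Moreover, $\sum_n nB_k(n)=\gamma_k/k$.
\end{lemma}
\proof Let $w=xe^w$. For $h\ge1$ the derivative of $F_h$ is $\prod\gamma_{k_i}w^{k_i}$ times a polynomial of degree $5h-5+2t$ in $(1-w)^{-1}$. The coefficients are polynomials in the $k_i$, and the leading one is a positive constant. This follows from~\cite{GJV}; an explicit version, due to Kazarian, is in~\cite{Zv}. Since $1-w\sim\sqrt{2(1-ex)}$, singularity analysis gives both estimates.

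For $h=0$ they follow from Hurwitz's formula
$$H^{(0)}_{k_1,\ldots,k_t}(n)=e^{-n}\,\frac{n^{n-k+t-3}}{(n-k)!}\prod_i\gamma_{k_i},\qquad k=\sum_i k_i.$$
This also gives $\sum_n nB_k(n)(ex)^n=\gamma_kw^k/k$, in which we put $x=1/e$. \qed

Suppose that all the critical points over some disc, which contains no $y_i$, lie in one component $K$ of its preimage. We call $K$ a {\em piece}, and write $|K|$ for its degree. Each component of $X\setminus K$ becomes a covering of $\PP$ when every boundary circle, of degree $l$ say, is capped by $z\mapsto z^l$.

The decomposition is {\em principal} if one of these components, the {\em main} one, has genus $g$ and contains at least $m-1$ of the $z_i$. In that case $K$ and the other components are planar, and each component has one boundary circle.

\begin{lemma}\label{Lpiece}
Count the completions of a given piece $K$ to a marked covering of degree $d$ and genus $g$, normalized with respect to the branch points outside the disc. The total is at most $C^{|K|}d^\theta$. The completions that are not principal, or whose main component has degree less than $d/2$, contribute at most $C^{|K|}d^{\theta-3/2}$.
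\end{lemma}
\proof The topological type and the gluings account for a factor $C^{|K|}$. Up to another such factor, a component of degree $n$ and genus $h$, with $t$ boundary circles and $m'$ marked points, contributes $n^\vartheta$, where
$$\vartheta=\tfrac52(g'-1)+m'-\tfrac32(t-1),\qquad g'=h+t-1.$$
Here $\vartheta\ge-5/2$, $\vartheta\ne-1$ and $\sum g'\le g$. We must convolve these powers.

If two or more exponents exceed $-1$, the convolution has exponent $\sum(\vartheta+1)-1\le\theta-3/2$, where the sum is over those exponents. Otherwise it has exponent $\max\vartheta\le\theta$, and $\max\vartheta\le\theta-3/2$ unless the decomposition is principal.

In the principal case, let $n$ be the total degree of the other components. They contribute $n^{-5/2}$, or $n^{-3/2}$ if they contain a marked point. The main component contributes $(d-n)^\theta$ or $(d-n)^{\theta-1}$, respectively. Summing over $n>d/2$ completes the proof. \qed

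Write $\cM=\cM_{g,m}$, and regard $\bM$ as a compact orbifold. The class $\kappa=\kappa_1$ is ample~\cite{Co}, and we fix a K\"ahler form $\Omega$ representing it. For an effective divisor $Z$, let $\|1_Z\|\le1$ be the norm of its canonical section in a smooth metric. Put $\Phi=1-\log\|1_{\partial\cM}\|^2$, and normalize $dd^c$ by $dd^c\log|z|^2=\delta_0$. We require three known facts.

\medskip\noindent{\bf (G1)} Every holomorphic map from $\{0<|\tau|<1\}$ to $\cM$ satisfies
$$\|\partial_\tau\|_\Omega\le C|\tau|^{1/C-1}\qquad(|\tau|\le1/2).$$
To see this, pass to a finite cover of $\bM$ that is a manifold and is \'etale over $\cM$~\cite{BP}. The map lifts after a base change of bounded degree. The Kobayashi metric of the interior is the Teichm\"uller metric~\cite{Ro}. This dominates the Weil--Petersson metric, and hence every smooth metric on the compactification~\cite{Ma}. The interior is thus hyperbolically embedded. By Noguchi's theorem~\cite{No}, the lifts extend across $0$ and the extensions form a normal family.

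\medskip\noindent{\bf (G2)} Give $X$ the metric induced by a fixed K\"ahler metric on the universal curve over $\bM$. Let $E$ denote any quantity $e^{C\Phi}$. The following crude bounds come from plumbing coordinates~\cite{Ma,Wo}. Each point of $X$ is the centre of a coordinate disc of radius $1/E$ that contains at most one marked point $z_i$, and on which the metric is within a factor $E$ of $|dz|$. On this disc, a cotangent vector to $\cM$ of unit $\Omega$-norm is a quadratic differential $\xi$ with
$$|\xi|\le E\,|dz|^2/|z-z_i|.$$
The denominator is omitted if there is no marked point. The hyperbolic metric on the complement of the marked points is at least $1/E$ times the metric of $X$. The same holds for the complement of any $m-1$ of them, if $(g,m)\ne(1,1)$.

\medskip\noindent{\bf (G3)} Let $c$ be the variable point of the universal curve, $\omega$ the relative dualizing sheaf, $\Delta_i$ the divisor $c=z_i$, and $L_i$ the cotangent line at $z_i$. The divisor classes
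$$D=c-z_1,\qquad D'=\omega-\chi z_1$$
have degree zero on the fibres. Their Deligne pairing is $\cP=\omega(-\chi\Delta_1)\otimes L_1^{-\chi-1}$. Over $\cM$ it is dual to a pull-back of the Poincar\'e bundle, so it has a canonical metric, with curvature $\Theta$ say. By~\cite[Theorem 1.1]{BHJ}, the logarithm of the ratio of this metric to a smooth metric on $\bM_{g,m+1}$ is $O(\Phi-\sum_i\log\|1_{\Delta_i}\|)$.

The curvature is bilinear in the two divisors. For equal divisors it is minus the Betti form. That form is semipositive, and its integral over a curve is, up to a constant, the N\'eron--Tate height~\cite{CGHX}. The height is in turn at most minus the self-intersection of the divisor. By the Cauchy--Schwarz inequality, every complete one-parameter family of generically smooth stable curves therefore satisfies
\begin{equation}\label{eTheta}
\int|\Theta|\le C\sqrt{D^2\,D'^2},
\end{equation}
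where the self-intersections are taken on its total space.

\medskip
Fix a constant $\Lambda$. A smooth real function $F$ on $\bM$ is {\em admissible}, with parameter $M\ge1$, if $|F|\le1$, its support lies in $\{\Phi\le M\}$, and there is a smooth closed $(1,1)$-form $\Omega_F$ such that
$$\pm M\,dd^cF\le\Omega_F\le e^{\Lambda M}\Omega,\qquad \int\Omega_F\le\Lambda\int\Omega\ \text{ on every complete curve}.$$
Every smooth compactly supported $F$ with $|F|\le1$ is admissible for some $\Lambda$ and $M$. Until the proof of Theorem~\ref{T1}, $F$ is admissible and all constants are {\em independent of $M$}. This uniformity will prevent mass from escaping.

We write $U\prec V$ if $|U|\le C^kd^\varepsilon V$ for every $\varepsilon>0$, where $C=C(g,m,A,\Lambda,\varepsilon)$. Here $k$ is the ramification index in the statement, or $1$ if there is none. In the proofs we assume that $k$ is at most a small multiple of $\log d$, so that $H_k(d)\asymp\gamma_kd^{\theta-m}$. The resulting estimates for means of $F$ are trivial for larger $k$.

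\section{Coverings with one moving branch point}

A {\em $k$-covering} is a marked covering of genus $g$ with a distinguished point $c$ of index $k\ge1$, all other branching being simple. Let $v=f(c)$. The other branch points and the $y_i$ will be called the {\em fixed values}. As $v$ varies, the $k$-coverings of degree $d$ form a curve, whose smooth completion is denoted by $\cH$. All degrees and integrals on $\cH$ are divided by the degree of $v\colon\cH\to\PP$.

Let $\pi_0\colon\cH\to\bM$ be given by $(X,z_1,\ldots,z_m)$. For $i\ge1$, let $\pi_i$ be obtained by replacing $z_i$ with $c$. When using such a $\pi_i$ we may discard $z_i$ and $y_i$, since this changes no mean value. Put
$$\eta_0=d^{-3/2},\qquad\eta_i=d^{-1}\quad(i\ge1).$$

Let $v$ approach a fixed value, and let $t$ be a local parameter there. Either nothing happens near $c$, or one of the following occurs.
\begin{itemize}
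\item {\em A join.} The local model is $f-v=z^k(z-a)$, with $t\asymp a^{k+1}$. The limit is a $(k+1)$-covering, and it arises from $k+1$ nearby coverings.
\item {\em A cut} $k=l+j$. The point $c$ lies on a neck with model $f-v=z^k/(z-a)^j$, where $t\asymp a^l$. The neck is attached to points of indices $l$ and $j$ by nodes with smoothing parameters $t^{1/l}$ and $t^{1/j}$. The limit arises from $lj$ nearby coverings. For a principal cut we take the main component to be the $l$-covering, and call the other component the {\em bubble}.
\item {\em A meeting of $c$ and $z_i$.} Here $z_i-c\asymp t^{1/k}$, and the limit arises from $k$ nearby coverings.
\end{itemize}
Relative to the degree of $\cH$, the number of joins is $H_{k+1}(d)/H_k(d)$, and the number of meetings with $z_i$ is $1/d$. The number of principal cuts with an unmarked bubble of index $j$ and degree $n$ is
\begin{equation}\label{eU}
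U_{j,n}=\Bigl(1-\frac nd\Bigr)^m\frac{B_j(n)H_{k-j}(d-n)}{H_k(d)}
=\frac{\gamma_{k-j}}{\gamma_k}B_j(n)+O(C^kd^{-1/2}n^{-2}),
\end{equation}
the estimate holding for $n\le d/2$. If the bubble contains $z_i$, the number is $nU_{j,n}/(d-n)$. By Lemma~\ref{Lpiece}, the number of cuts that are not principal or have $n>d/2$ is $\prec d^{-3/2}$.

\begin{lemma}\label{Ldeg}
We have $\int_\cH\pi_i^*\Omega\prec\eta_i$. Moreover, $D^2\prec d^{-1}$ on the family of stable $(m+1)$-pointed curves, and $D'^2\prec d^{-3/2}$ on the family of stable $m$-pointed curves.
\end{lemma}
\proof Let $\psi_i=\deg\pi_0^*L_i$, and consider the section $df(z_i)$ of this bundle. It vanishes to order $k-1$ when $c$ meets $z_i$. It has poles of total order $lj(1/l+1/j)=k$ when $z_i$ lies on a bubble. At the other cuts the component containing $z_i$ is stable, so there are no further zeros or poles. By~(\ref{eU}) and Lemma~\ref{Lcount},
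$$\psi_i=\frac{k-1}d-k\sum_{j,n}\frac{nU_{j,n}}{d-n}
=\frac1d\Bigl(k-1-\frac k{\gamma_k}\sum_{j=1}^{k-1}\frac{\gamma_j\gamma_{k-j}}j\Bigr)+O(C^kd^{-3/2}\log d).$$
The bracket vanishes, since $\sum\gamma_jx^j/j=w$, $\sum\gamma_jx^j=w/(1-w)$ and $w^2/(1-w)=w/(1-w)-w$. Thus $\psi_i\prec d^{-3/2}$.

By the Hodge index theorem, the intersection form is negative semidefinite on classes of fibre degree zero. Hence
$$D'^2=\omega^2-\chi(\chi+2)\psi_1\le0,\qquad 0\le\deg\pi_0^*\kappa=\omega^2+\sum_i\psi_i.$$
It follows that $\omega^2$, $D'^2$ and $\deg\pi_0^*\kappa$ are all $\prec d^{-3/2}$.

The local models give $\deg\Delta_i=1/d+\sum_{j,n}jnU_{j,n}/(d-n)\prec d^{-1}$. Pull $D'$ back to the $(m+1)$-pointed family, and let $\omega\cdot c$ be the degree of $\omega$ along $c$. Then
\begin{align*}
-D^2&=\omega\cdot c+\textstyle\sum_i\deg\Delta_i+\psi_1+\deg\Delta_1,\\
D\cdot D'&=\omega\cdot c-\chi\deg\Delta_1-(\chi+1)\psi_1.
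\end{align*}
The inequality $(D\cdot D')^2\le D^2D'^2$ forces $\omega\cdot c\prec d^{-1}$, so $D^2\prec d^{-1}$. Finally, the ample class $\kappa_1$ of $\bM_{g,m+1}$ has degree $\deg\pi_0^*\kappa+\omega\cdot c+\sum_i\deg\Delta_i\prec d^{-1}$, and each $\pi_i$ factors through $\bM_{g,m+1}$. \qed

\begin{lemma}\label{Llog}
Suppose that the fixed values, possibly with one more point adjoined, are $A$-separated. Let $\ell$ be the minimum of $1$ and the distance from $v$ to these points, and let $N=\|d\pi_i(\partial_v)\|_\Omega$ for a unit vector $\partial_v$. Then
$$\int_\cH\Bigl(\Phi\circ\pi_i+\log\frac1\ell+\log^+\frac1N\Bigr)\,|dd^c(F\circ\pi_i)|\prec\eta_i.$$
\end{lemma}
\proof Put $L=C^k(M+\log d)$ with $C$ large, and treat the three terms separately. The set on which a term is at most $L$ contributes at most $(L/M)\int\pi_i^*\Omega_F\prec\eta_i$. This disposes of the first term, since $\Phi\le M$ on the support of $F$.

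Elsewhere we bound $|dd^c(F\circ\pi_i)|$ by $Ce^{\Lambda M}N^2$ times spherical area. The set $N<e^{-L}$ then contributes $O(d^{-3})$ to the third term. The ramification indices of $\cH\to\PP$ are at most $(k+1)^2$, so (G1) gives
$$N\le C\ell^{-1}(d^A\ell)^{1/(Ck^2)}\qquad(\ell<e^{-L}).$$
Hence the set $\ell<e^{-L}$ contributes $O(d^{-3})$ to the second term. \qed

\begin{lemma}\label{Lmove}
Suppose that the fixed values are $A$-separated and that $v',v''$ are at distance at least $d^{-A}$ from them. Then the means of $F\circ\pi_i$ over the fibres $v=v'$ and $v=v''$ differ by $\prec\eta_i$.
\end{lemma}
\proof The mean over a fibre is a bounded function of $v$, whose $dd^c$ is the push-forward of $dd^c(F\circ\pi_i)$. The difference is therefore
$$\int_\cH\log\frac{[v,v']^2}{[v,v'']^2}\,dd^c(F\circ\pi_i),$$
where $[\cdot,\cdot]$ is chordal distance. Apply Lemma~\ref{Llog}. \qed

\section{Two recurrence equations}

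We now take $y_i=i+1$, and let the simple branch points be independent and uniform on the unit circle. This configuration is $5$-separated with probability $1-O(d^{-3})$. For $0\le i\le m$, let $\alpha_{k,i}(d)$ be the expectation of $F\circ\pi_i$ over $k$-coverings of degree $d$ with $v=0$. Then $a(d)=\alpha_{1,0}(d)$ is the expectation of $\langle F\rangle$. Put
$$R_k(d)=d^{-1/2}\sum_{0\le n\le d/2}(n+1)^{-2}\max_{l\le k,\ i}|\alpha_{l,i}(d-n)-a(d)|.$$

The quantity $R_k$ arises as follows. Suppose that an approximate linear relation among the $\alpha_{l,i}(d-n)$, $l\le k$, also holds for the constant function $1$. Then we may subtract $a(d)$ from every term, and afterwards alter the coefficients by $O(C^kd^{-1/2}(n+1)^{-2})$, at a cost $\prec R_k(d)$.

The first equation lowers the index. Put $\eta_0'=d^{-5/4}$ and $\eta_i'=d^{-1}$ for $i\ge1$.

\begin{proposition}\label{Pdown}
We have $\gamma_{k+1}=2\gamma_k+\sum_{j<k}\sum_nj^2\gamma_{k-j}B_j(n)$, and
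\begin{multline*}
\gamma_{k+1}\alpha_{k+1,i}(d)-2\gamma_k\alpha_{k,i}(d)-\sum_{j=1}^{k-1}\sum_{n\le d/2}j^2\gamma_{k-j}B_j(n)\,\alpha_{k-j,i}(d-n)\\
\prec R_{k+1}(d)+\eta_i'.
\end{multline*}
\end{proposition}
\proof If $(g,m)=(1,1)$ then $\pi_1=\pi_0$, and only $i=0$ needs to be considered. Fix a $5$-separated configuration.

The leading coefficient of $f-v$ at $c$ is a meromorphic section $s$ of $(T_c^*X)^k\otimes v^*T\PP$ on $\cH$. By the local models, its divisor over $\cM$ consists of a simple zero at each join and poles of total order $lj\cdot j/l=j^2$ at each principal cut.

If $i\ge1$, put $s'=s$ and identify $T^*_cX$ with $\pi_i^*L_i$. If $i=0$, put $s'=s/1_{\Delta_1}^{k\chi}$, which is a section of $\cP^k\otimes L_1^{k(\chi+1)}\otimes v^*T\PP$. Use the canonical metric on $\cP$, smooth metrics on the $L_i$ over $\bM$, and the round metric on $\PP$. Let $u=\log\|s'\|^2$, and let $\sigma$ be round area of total mass one. Writing $F$ for $F\circ\pi_i$, the Poincar\'e--Lelong formula, (\ref{eTheta}) and Lemma~\ref{Ldeg} give
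\begin{equation}\label{ePL}
\sum_{\mathrm{div}(s')}F-2\int_\cH F\,v^*\sigma-\int_\cH u\,dd^cF\prec\eta_i'.
\end{equation}

We next bound $u$. Let $\varphi\colon\DD\to X$ be the univalent map with $\varphi(0)=c$ and $f(\varphi(\zeta))=v+(\ell/C)\zeta^k$, in a stereographic coordinate centred at $v$. It omits all marked points other than $c$. Put $\varrho=\|\varphi'(0)\|$. In the notation of (G2), $\|s\|$ in a smooth metric is within a factor $E^k$ of $\ell/\varrho^k$.

By the Schwarz lemma, $\varrho\le E$ and $\varphi$ maps a disc of radius $1/E$ into one coordinate disc. On the circle of half that radius, Koebe's theorems give $|\varphi'|\le E\varrho$ and $|\varphi-z'|\ge\varrho/E$, where $z'$ is the marked point of the coordinate disc, if there is one. They also show that $c$ is at distance at least $\varrho/E$ from the other marked points. Thus $|\varphi^*\xi|\le E\varrho\,|d\zeta|^2$ on this circle, for every unit covector $\xi$.

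Moving $v$ reglues $\varphi(\DD)$ along the vector field $\partial/\partial f$. Hence $\xi$ pairs with $\partial_v$ as a constant multiple of $\mathrm{Res}_c\,\xi/df$, and so $N\le E^k\varrho/\ell$. Combining these bounds with (G3), we obtain
$$|u|\le Ck^2\Bigl(\Phi+\log\frac1\ell+\log^+\frac1N\Bigr).$$
By Lemma~\ref{Llog}, the last integral in~(\ref{ePL}) may be dropped.

Now average over configurations, discard the cuts with $n>d/2$, and move $f(c)$ to $0$ in every term by Lemma~\ref{Lmove}. The branch points of a main component are again independent and uniform, so
\begin{equation}\label{eloop}
\frac{H_{k+1}(d)}{H_k(d)}\alpha_{k+1,i}(d)-2\alpha_{k,i}(d)-\sum_{j<k}\sum_{n\le d/2}j^2U_{j,n}\,\alpha_{k-j,i}(d-n)+\Sigma\prec\eta_i'.
\end{equation}
Here $\Sigma$ comes from marked bubbles and from $\Delta_1$. It is a combination of the $\alpha_{l,i'}(d-n)$, $l\le k$, with coefficients $O(C^kd^{-1}(n+1)^{-3/2})$ that do not depend on $F$. For $i\ge1$ it is absorbed in the error, as is the change in $U_{j,n}$ caused by discarding $z_i$.

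Relation~(\ref{eloop}) also holds for the function $1$. For $i=0$ this follows by taking the degree of $s'$. Indeed $\deg\cP=D\cdot D'\prec d^{-5/4}$, and the cuts that are not principal, at which $s$ has bounded order in $t$, contribute $\prec d^{-3/2}$. The case $i\ge1$ follows from the case $i=0$.

Letting $d\to\infty$ in the relation for $1$ gives the stated identity. The estimate follows by replacing the coefficients in~(\ref{eloop}) with their limits, using~(\ref{eU}) and Lemma~\ref{Lcount}. \qed

The second equation lowers the degree. Put $r_0=\lfloor\log d/\sqrt{\log\log d}\rfloor$. Then $C^{r_0}=d^{o(1)}$, while $r_0!$ grows faster than any power of $d$.

\begin{proposition}\label{Pup}
There are numbers $q_k(n)\ge0$ for $k,n\ge1$, independent of $F$ and $d$, such that $\sum q_k(n)=1$, $q_1(1)>0$, $q_k(n)\le C^kn^{-5/2}/k!$ and
$$a(d)-\sum_{k\le r_0}\sum_{n\le d/2}q_k(n)\,\alpha_{k,0}(d-n)\prec R_{r_0}(d)+d^{-3/2}.$$
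\end{proposition}
\proof We remove a neighbourhood of a random pole, and show that this has little effect on the mean of $F$.

\medskip\noindent{\em Connected sets and stars.}
Form the graph whose vertices are the $d$ components of $f^{-1}(\DD)$ and whose edges are the critical points, labelled by the branch points. Given a set $S$ of $r$ edges, push the corresponding branch points slightly into $\DD$, and the others slightly out. Then $S$ is connected exactly when its critical points lie in one piece $K$ over $\DD$. In this case $|K|\le r+1$, and $K$ is determined by the edge-labelled ribbon graph $S$.

There are at most $C^r$ rooted ribbon graphs with $r$ edges and genus at most $g$~\cite{BC}, so at most $C^rr!$ pieces for each set of labels. The choice of this set contributes $1/r!$ to the normalized count. The normalized number of all marked coverings is of order $d^{\theta-1}$. By Lemma~\ref{Lpiece},
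\begin{equation}\label{econn}
\mathbb E\,\#\{S\text{ connected},\ |S|=r\}\le C^rd.
\end{equation}

Each pole lies in one of the $d$ discs over the exterior of $\DD$. Its {\em star} is the set of critical points on the boundary of this disc. A star is a closed walk, so it is connected. Its labels occur in the cyclic order of the branch points, so they are determined by a rooting. The factor $r!$ is therefore absent, and a uniformly chosen pole has a star of size $r$ with probability at most $C^r/r!$.

By Lemma~\ref{Lpiece}, outside an event of probability $O(d^{-3/2})$, this star has size at most $r_0$ and gives a principal decomposition whose main component has degree at least $d/2$. We restrict attention to such stars.

For connected $S$ with $|S|\le r_0$, let $Y_S$ be the number of connected sets of size at most $2r_0$ that contain $S$. Call $S$ {\em good} if $Y_S\le d^\varepsilon$. For fixed $p$, the sum $\sum_SY_S^p$ counts $(p+1)$-tuples of sets whose union is connected and has size at most $2pr_0$. By~(\ref{econn}), its expectation is at most $d^{1+o(1)}$. Taking $p$ large, we see that the expected number of connected sets of size at most $r_0$ that are not good is $O(d^{-3})$. We discard these too.

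An edge lies in at most $4^{r_0}d^\varepsilon$ good sets. For if $S$ is one of them, then any other one, $S'$, is a subset of a set $S\cup S'$ counted by $Y_S$.

\medskip\noindent{\em Twisting.}
Fix the labels $S$ and the positions of the other branch points. Let $\cV$ be the space of marked coverings for which the branch points in $S$ lie in $\DD$, and $S$ is connected and good. Both conditions are preserved when these points move in $\DD$, since $Y_S$ depends only on $X\setminus K$. Thus $\cV$ is a finite covering of $\DD^r$ with its diagonals removed.

For distinct points $(v_i)_{i\in S}$ on the unit circle, the part of $\cV$ over $\{(\zeta v_i):0<|\zeta|<1\}$ is a union of punctured discs, which we call {\em twist discs}. A full turn of $\zeta$ reglues each boundary circle of $K$ with a shift by one sheet. Each twist disc therefore has degree at most $2^{|K|}$ over the $\zeta$-disc. Let $\tau$ be the root of $\zeta$ that uniformizes it.

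The set $S$ is the star of a given pole exactly when two conditions hold: the disc of the pole has no other critical point on its boundary, and a lift of the outward radial ray from each critical point in $S$ reaches this disc. Both conditions are constant on a twist disc, as is the type of the decomposition. The law of $(v_i)$ is invariant under rotation. In computing $a(d)$ we may therefore replace $F$ by its mean over $|\tau|=1$.

Green's formula gives
\begin{equation}\label{eGreen}
\Bigl|\mathop{\rm mean}_{|\tau|=1}F-F|_{\tau=0}\Bigr|\le\int\log\frac1{|\tau|^2}\,|dd^cF|\le C\log d\int\Omega_F+O(d^{-3}),
\end{equation}
with integrals over the twist disc. For the last inequality, split the disc at $\log(1/|\tau|)=C(M+\log d)$ and use (G1) on the inner part.

\medskip\noindent{\em The area of the twist discs.}
Push $\Omega_F$ forward from $\cV$ to $\DD^r$. The map to $\bM$ is the restriction of an algebraic map, so the result is a closed positive current $T$ with locally integrable coefficients. Take a plurisubharmonic potential for $T$, and let $G(t_1,\ldots,t_r)$ be half its mean over the torus $|v_i|=e^{t_i}$.

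By Jensen's formula, $\partial G/\partial t_i$ is the $T$-area of the coordinate disc $|v_i|<e^{t_i}$, averaged over the other arguments. This area is continuous on the closed orthant $t_1,\ldots,t_r\le0$. Indeed, for generic arguments (G1) gives uniform integrability, and the area of the complete curve gives a bound independent of the arguments.

Jensen's formula also shows that the derivative of $G(t,\ldots,t)$ is at least the mean $T$-area of $\{(\zeta v_i):0<|\zeta|<e^t\}$. This derivative is $\sum_i\partial G/\partial t_i$. Letting $t\to0$, we conclude that the mean total area of the twist discs is at most that of the coordinate discs.

For a covering with all branch points on the circle, let $\mathcal A_i$ be the $\Omega_F$-area swept out when the $i$-th branch point alone ranges over $\DD$. Lemma~\ref{Ldeg} with $k=2$ gives $\mathbb E\mathcal A_i\prec d^{-3/2}$. Summing over $S$, the expected area of the twist discs, per covering, is at most
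$$\mathbb E\sum_{S\text{ good}}\ \sum_{i\in S}\mathcal A_i\le4^{r_0}d^\varepsilon\sum_{i=1}^b\mathbb E\mathcal A_i=O(d^{-1/2+2\varepsilon}).$$
A twist disc has degree $d^{o(1)}$, and a set is the star of at most $r_0+1$ poles. The pole is chosen among $d$. By~(\ref{eGreen}), replacing $F$ with $F|_{\tau=0}$ therefore changes $a(d)$ by $\prec d^{-3/2}$.

\medskip\noindent{\em The value at the centre.}
The stable curve at $\tau=0$ is the capped main component. It is a $k$-covering of degree $d-n$ with $v=0$, and a marked point that lay outside it is replaced by $c$. Here $n\ge1$, since the chosen pole has been removed.

The removed part consists of $K$, the disc of the pole, and at most $r$ further planar components. Let $q_k(n)/\gamma_k$ be the normalized number of unmarked parts of this kind, including the choices of gluing and with no restriction on $r$. By the count of stars and Lemma~\ref{Lcount},
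$$q_k(n)\le\sum_{r\ge k}\frac{C^r}{r!}\,n^{-5/2}.$$
The star with two edges shows that $q_1(1)>0$. The removed part contains $n$ points over each $y_i$. Up to an error $\prec d^{-3/2}$, we have thus expressed $a(d)$ as
$$\sum_{k\le r_0}\sum_{n\le d/2}\frac{q_k(n)H_k(d-n)}{\gamma_kH_1(d)}\Bigl(1-\frac nd\Bigr)^m\Bigl(\alpha_{k,0}(d-n)+\frac n{d-n}\sum_{i=1}^m\alpha_{k,i}(d-n)\Bigr).$$
The same enumeration applies to the function $1$, and letting $d\to\infty$ gives $\sum q_k(n)=1$. The result follows on replacing the coefficients with their limits. \qed

\section{Proof of the main result}

\begin{lemma}\label{Lrenew}
For admissible $F$ we have $a(d)-a(d-1)\prec d^{-5/4}$.
\end{lemma}
\proof Suppose that, for some $\beta\in[0,1]$,
\begin{equation}\label{ehyp}
\alpha_{k,i}(d-n)-a(d)\prec(n+1)d^{-\beta}\qquad(0\le n\le d/2).
\end{equation}
This is true for $\beta=0$. It implies that $R_k(d)\prec d^{-\beta-1/2}$. Put $\beta'=\min(\beta+1/2,\,5/4)$.

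After division by $\gamma_{k+1}$, the coefficients in Proposition~\ref{Pdown} are the transition probabilities of a Markov chain. Each step lowers the index, and lowers the degree by some $n\ge0$. Let $P_k$ be the law of the total loss of degree in passing from index $k$ to index $1$.

Given the sequence of indices, the losses are independent. Each is zero or has law proportional to some $B_j$, $j<k$. If their sum is $n$, then one of them is at least $n/k$. Hence $P_k(n)\le C^k(n+1)^{-5/2}$. Iterate Proposition~\ref{Pdown}, stopping if the total loss exceeds $d/2$. This gives
\begin{equation}\label{eiter}
\alpha_{k,i}(d)-\sum_{n\le d/2}P_k(n)\,\alpha_{1,i}(d-n)\prec d^{-\beta'}+\eta_i'.
\end{equation}

Substitute the case $i=0$ into Proposition~\ref{Pup}. Setting $a(d)=0$ where it is undefined, we obtain the renewal equation
\begin{equation}\label{erenew}
a(d)-\sum_{n\ge1}P(n)\,a(d-n)\prec d^{-\beta'},\qquad P=\sum_kq_k*P_k.
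\end{equation}
Here $P$ is a probability distribution on the positive integers, with $P(1)>0$ and $P(n)=O(n^{-5/2})$.

The series
$$Q(z)=\frac{1-\sum_nP(n)z^n}{1-z}$$
has coefficients $O(n^{-3/2})$. It has no zero on the closed unit disc, since $P(1)>0$ and $Q(1)$ is the mean of $P$. By Wiener's lemma for polynomial decay~\cite{Ja}, the coefficients of $1/Q$ are also $O(n^{-3/2})$. Their convolution with the left side of~(\ref{erenew}) is $a(d)-a(d-1)$. Since $\beta'<3/2$,
$$a(d)-a(d-1)\prec d^{-\beta'}.$$

Lemma~\ref{Lmove} gives $\alpha_{1,i}(d)-a(d)\prec d^{-1}$, and $\sum_nnP_k(n)\le C^k$. Thus~(\ref{eiter}) yields~(\ref{ehyp}) with $\min(\beta',1)$ in place of $\beta$. Taking $\beta=0,\frac12,1$ in turn proves the lemma. \qed

\proof {\bf [Theorem~\ref{T1}]}
By Lemma~\ref{Lrenew}, $a(d)$ has a limit $a(\infty)$, and
\begin{equation}\label{erate}
a(d)-a(\infty)\prec d^{-1/4}
\end{equation}
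uniformly in $M$. On smooth compactly supported functions, $F\mapsto a(\infty)$ is a positive linear functional of norm at most one. It is therefore given by a measure $\nu_{g,m}$ of mass at most one.

Any $A$-separated configuration can be changed into the random one by moving the branch points one at a time, and then each $y_i$ at most twice. With probability $1-O(d^{-3})$, all the intermediate configurations are separated, with a larger value of $A$. By Lemma~\ref{Lmove}, moving a branch point ($k=2$) costs $\prec d^{-3/2}$, and moving $y_i$ ($k=1$) costs $\prec d^{-1}$. Hence $\langle F\rangle-a(d)\prec d^{-1/2}$, which proves the estimate in the theorem.

It remains to show that $\nu_{g,m}(\cM\setminus Z)=1$ for every effective divisor $Z$ on $\bM$ that contains the boundary. Put $\Phi_Z=1-\log\|1_Z\|^2$, with the norm chosen so that $\Phi_Z\ge\Phi$. Let $h_1\colon[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. Let $h_2$ be smooth, linear on $[2,\infty)$, and satisfy $h_2''\ge|h_1''|$. Away from $Z$, define
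$$F=h_1(\Phi_Z/M),\qquad\Omega_F=C\Omega+dd^c\bigl(Mh_2(\Phi_Z/M)\bigr).$$

The form $dd^c\Phi_Z$ extends smoothly across $Z$, and for $h=h_1,h_2$,
$$dd^c\bigl(Mh(\Phi_Z/M)\bigr)=M^{-1}h''\,d\Phi_Z\wedge d^c\Phi_Z+h'\,dd^c\Phi_Z.$$
So $\Omega_F$ extends to a smooth closed form, whose class does not depend on $M$, and $\Omega_F\ge\pm M\,dd^cF$ if $C$ is large. Also $\|d\Phi_Z\|\le e^{CM}$ where $\Phi_Z\le2M$. Since $\kappa$ is ample, $F$ is admissible with $\Lambda$ independent of $M$. Letting $M\to\infty$ in~(\ref{erate}), we find that
$$\nu_{g,m}(\cM\setminus Z)\ge\mathrm{Prob}\bigl((X,z_1,\ldots,z_m)\notin Z\bigr)-Cd^{-1/5},$$
where the probability refers to the random configuration in degree $d$.

This probability is $1$ when $d$ is large. Indeed, a map $f$ of degree $d$ with $f(z_i)=y_i$ is given by a line bundle and a pair of sections subject to $m$ independent linear conditions. The tuples $(X,z_1,\ldots,z_m,f)$ therefore form an irreducible family of dimension $b$ that dominates $\cM$. Those lying over $Z$ have their branch points in a proper subvariety of $(\PP)^b$, and this meets the real torus in a null set. Letting $d\to\infty$ completes the proof. \qed

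\section{A scaling limit for the area measure}\label{Sarea}

A covering carries the probability measure $\mu_f=f^*\sigma/d$. To remove the continuous automorphisms of $X$, mark it at $m_0$ independent samples from $\mu_f$, where $m_0=3,1,0$ for $g=0$, $g=1$ and $g\ge2$, respectively. For $g=0$, sending the samples to $0,1,\infty$ makes $\mu_f$ a random measure on the Riemann sphere. In general, measures on varying surfaces are compared in the weak topology on the universal curve.

\begin{corollary}
Let $f$ be a random simple covering of genus $g$ and degree $d$. Suppose that its branch points are either prescribed and $A$-separated, or independent and uniform on the sphere. As $d\to\infty$, $(X,z_1,\ldots,z_{m_0},\mu_f)$ converges in law to a random marked surface of genus $g$ with an atomless probability measure. The limit does not depend on the branch points.
\end{corollary}
\proof To sample $m$ points from $\mu_f$ is to choose $y_1,\ldots,y_m$ independently from $\sigma$ and then to choose uniform preimages. With probability tending to one, the resulting configuration is separated, for a suitable value of $A$. By Theorem~\ref{T1}, the surface with $m$ samples converges in law to $\nu_{g,m}$ for each $m\ge m_0$.

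The case $m=m_0$ gives tightness, because the space of marked surfaces with a probability measure is proper over $\cM_{g,m_0}$. By the Stone--Weierstrass theorem, the law of a subsequential limit is determined by the laws of its finite samples. These are the $\nu_{g,m}$, so the limit is unique. Finally, $\nu_{g,m_0+2}$ has mass one on $\cM_{g,m_0+2}$. Two further samples are therefore almost surely distinct, and the limiting measure has no atoms. \qed

\end{document}
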